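\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\mob}{\operatorname{mob}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Almost invariant measures on the torus}
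\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be $\SL_d(\bZ)$ or $\Sp_d(\bZ)$, with $d\geq 5$, acting on the torus $\bR^d/\bZ^d$. Its invariant measures are the combinations of Haar measure and finite orbits. We prove that this classification is stable, uniformly over all scales. In particular, if the generators move a probability measure by at most $\delta$ in the Wasserstein distance, then the measure can be made invariant by displacing all but an arbitrarily small part of its mass by $O(\delta)$. The linear bound is optimal. We deduce a closing lemma for sets of $N$ points that is valid up to the critical error $N^{-1/d}$. Finally, for abelian schemes with full monodromy over a complex curve, we describe the conjugates of a point of canonical height $h$ down to the scale $\sqrt{h}$.
\end{abstract}

\maketitle

\section{Introduction}

Suppose $\Gamma$ is the group $\SL_d(\bZ)$ or, for even $d$, the group $\Sp_d(\bZ)$ of symplectic $d\times d$ integer matrices, acting on $\bT=\bR^d/\bZ^d$. We fix a finite generating set $S$ of $\Gamma$. We let $\omega_\infty$ denote the Haar probability measure on $\bT$, and $\omega_q$ the uniform probability measure on the points of exact order $q$. The finite measures
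\begin{equation}\label{algebraic}
\nu=\alpha_\infty\,\omega_\infty+\sum_{q\geq 1}\alpha_q\,\omega_q,\qquad \alpha_\infty,\ \alpha_q\geq 0,
\end{equation}
are $\Gamma$-invariant, and we write $\cI$ for the set of all of them.

There are no other finite invariant measures. Burger proved this for $\SL_d(\bZ)$ \cite[Proposition 9]{Burger}. Closed invariant sets for much more general groups were classified by Guivarc'h--Starkov and Muchnik \cite{GS, Muchnik}, and stationary measures by Bourgain--Furman--Lindenstrauss--Mozes and Benoist--Quint \cite{BFLM, BQ}. The theorem of \cite{BFLM} and its extension by He and de Saxc\'e \cite{HdS} are quantitative. They can be applied to a measure that is invariant only up to an error $\delta$, by following the measure along words of length comparable to $\log(1/\delta)$. Such words magnify the error by a power of $1/\delta$, so the resulting description holds at a scale $\delta^\kappa$, with an unspecified exponent $\kappa>0$. Similar losses are familiar from effective equidistribution on homogeneous spaces \cite{EMV}.

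In this article, we show that no loss of scale is necessary when $d\geq 5$. For probability measures $\mu,\nu$ on $\bT$ and $r>0$, set
$$W(\mu,\nu)=\inf_\pi\int |x-y|\,d\pi,\qquad W_r(\mu,\nu)=\inf_\pi\int\min\Big\{1,\frac{|x-y|}{r}\Big\}\,d\pi,$$
where $\pi$ runs over the couplings of $\mu$ and $\nu$, and $|x-y|$ is the Euclidean distance on $\bT$. Thus $W_r$ is small when the two measures look alike at scale $r$. We prove:

\begin{theorem}\label{main}
Let $d\geq 5$. For every $\eta>0$ there is an $\eps>0$ with the following property. If $r>0$ and $\mu$ is a probability measure on $\bT$ with
$$W_r(\gamma\mu,\mu)\leq\eps\quad\mbox{for all }\gamma\in S,$$
then $W_r(\mu,\nu)\leq\eta$ for some probability measure $\nu\in\cI$.
\end{theorem}

The content of the theorem is that $\eps$ does not depend on $r$. For a fixed $r$, it is equivalent to the classification of invariant measures, by compactness. Taking $r$ proportional to the error, we obtain the classification with the optimal exponent:

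\begin{cor}\label{linear}
Let $d\geq 5$. For every $\eta>0$ there is a constant $C$ with the following property. If $\delta>0$ and $\mu$ is a probability measure on $\bT$ with $W(\gamma\mu,\mu)\leq\delta$ for all $\gamma\in S$, then there are a probability measure $\nu\in\cI$ and a coupling $\pi$ of $\mu$ and $\nu$ such that
$$\pi\{(x,y): |x-y|>C\delta\}\leq\eta.$$
\end{cor}

For measures with finite support, this gives a closing lemma for the whole group.

\begin{cor}\label{closing}
Let $d\geq 5$. For every $\eta>0$ there are constants $c,C>0$ with the following property. Let $x_1,\ldots,x_N\in\bT$ and $0<\delta\leq cN^{-1/d}$. Suppose that for each $\gamma\in S$ there is a permutation $p_\gamma$ with
$$\frac1N\sum_{i=1}^N|\gamma x_i-x_{p_\gamma(i)}|\leq\delta.$$
Then all but $\eta N$ of the points $x_i$ lie within $C\delta$ of a torsion point of order at most $CN^{1/d}$.
\end{cor}

\begin{remark}
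The permutations $p_\gamma$ need not satisfy the relations of $\Gamma$. The distance $C\delta$ cannot be reduced, and the exceptional mass $\eta$ in Corollary \ref{linear} cannot be removed. The threshold $N^{-1/d}$ is also the natural one, because every well-spread set of $N$ points is almost invariant with an error of that size. See Section \ref{examples}.
\end{remark}

Almost invariant measures arise in arithmetic geometry. Let $\mathcal A\to Y$ be a principally polarized abelian scheme of relative dimension $d/2$ over a smooth quasiprojective complex curve. Let $\hat h$ be the N\'eron--Tate height on $\mathcal A(\overline{\bC(Y)})$ attached to a symmetric, relatively ample line bundle. Over a relatively compact coordinate disk $U\subset Y$, a symplectic basis of periods identifies every fiber with $\bT$. The conjugates of a point $P$ then define a probability measure $\mu_{P,t}$ on $\bT$ for each $t\in U$. Limits of such measures, as $\hat h(P)\to0$, are invariant under monodromy; this principle underlies the proof of the geometric Bogomolov conjecture by Cantat, Gao, Habegger and Xie \cite{CGHX}. Corollary \ref{linear} gives a description for each individual point:

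\begin{theorem}\label{heights}
Suppose that $d\geq 6$ and that the monodromy group of $\mathcal A\to Y$ is $\Sp_d(\bZ)$. For every $\eta>0$ there is a constant $C$ with the following property. For each $P\in\mathcal A(\overline{\bC(Y)})$ with $\hat h(P)>0$, there is a probability measure $\nu\in\cI$ such that, for all $t\in U$ outside a set of area at most $\eta$, some coupling $\pi$ of $\mu_{P,t}$ and $\nu$ satisfies
$$\pi\{(x,y):|x-y|>C\,\hat h(P)^{1/2}\}\leq\eta.$$
\end{theorem}

\begin{remark}
We do not know whether Theorem \ref{main} holds for $d=2,3,4$, or for thin subgroups. The fourth moment estimate of Proposition \ref{fourth} uses $d\geq5$ twice, and the spectral gap in Lemma \ref{poincare} uses that $\Gamma$ is a lattice. We argue by contradiction and do not compute $\eps$ in terms of $\eta$.
\end{remark}

\bigskip\noindent{\bf Comments on related work.}
Measures that are nearly invariant in the Wasserstein sense were constructed for expanding circle maps by Kloeckner \cite{Kloeckner}, and for pairs of toral endomorphisms by Finamore, Gomes and Rodrigues \cite{FGR}. Gekhtman, Machado, Solan and Yifrach study measures that are almost stationary for the heat kernel \cite{GMSY}.

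Several of our tools are borrowed. The average over rotated ellipsoids in Section \ref{diffuse} is modelled on Eskin--Margulis--Mozes \cite{EMM}, and the averaging of entropy over scales on Hochman--Shmerkin \cite{HS}. Lemma \ref{poincare} is a discrete relative of the local spectral gap of \cite{BISG, GMP}. Property (T) of the stabilizer of a vector was used to study linear actions by Popa and Vaes \cite{PV}. Sorting the terms of a moment by their rank, as in Section \ref{gcd}, goes back to Rogers \cite{Rogers}.

\bigskip
\section{Almost invariance}

\subsection{Preliminaries}\label{preliminaries}
Points of $\bR^d$ are columns, frequencies are rows, and $e(t)=e^{2\pi it}$. We write $B$ for the closed unit ball of $\bR^d$ and $|\sigma|$ for the total variation of a measure $\sigma$. Measures on $\bT$ are identified with periodic measures on $\bR^d$ when convenient. Implied constants in the notation $\lesssim$ depend only on $\Gamma$, $S$, and auxiliary choices that are fixed along the way. From now on $d\geq5$.

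Let $G$ be $\SL_d(\bR)$ or $\Sp_d(\bR)$, according to $\Gamma$. We use the following standard facts; for property (T), see \cite[\S\S1.4, 1.5, 1.7]{BHV}.
\begin{enumerate}
\item $\Gamma$ is a lattice in $G$ with property (T). It is transitive on primitive integer vectors and ergodic on $(\bT,\omega_\infty)$.
\item The group $G\cap\SO(d)$ is transitive on the unit sphere.
\item (Mahler's criterion.) If $g\in G$ and $g\bZ^d\cap\eps B=\{0\}$, then $\|g\gamma\|\leq C(\eps)$ for some $\gamma\in\Gamma$.
\item The stabilizer $H\subset G$ of the row vector $e_1$ is $\SL_{d-1}(\bR)\ltimes\bR^{d-1}$, or the semidirect product of $\Sp_{d-2}(\bR)$ with a Heisenberg group. It is unimodular and has property (T), and $\Gamma_1=\Gamma\cap H$ is a lattice in it.
\end{enumerate}

For a signed measure $\sigma$ on $\bT$, put
$$\|\sigma\|_r=\sup\Big\{\int u\,d\sigma:\ |u|\leq1,\ \operatorname{Lip}(u)\leq 1/r\Big\}\leq|\sigma|.$$
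By Kantorovich duality, $W_r(\mu,\nu)\leq\|\mu-\nu\|_r\leq2W_r(\mu,\nu)$ for probability measures. We have $\|\gamma\sigma\|_r\leq\|\gamma\|\,\|\sigma\|_r$ and
\begin{equation}\label{monotone}
\|\sigma\|_r\leq\|\sigma\|_\rho\leq(r/\rho)\,\|\sigma\|_r\qquad(\rho\leq r).
\end{equation}
For a Schwartz function $\psi$, let $\psi_r$ be the periodization of $r^{-d}\psi(x/r)$. Moving the convolution onto the test function gives
\begin{equation}\label{smoothing}
\|\sigma*\psi_r\|_{L^1}\leq C_\psi\|\sigma\|_r,\qquad \|\sigma*\psi_\rho-\sigma\|_r\leq C_\psi\,\frac{\rho}{r}\,|\sigma|,
\end{equation}
where the second inequality assumes $\int\psi=1$.

\subsection{Almost invariance: the set up}\label{set up}
We fix a non-principal ultrafilter on $\bN$. All limits in the index $n$ are taken along it, and ``almost all $n$'' refers to it. We often drop $n$ from the notation. We will use the {\em diagonal principle}: if, for each $K\in\bN$, a property $\mathcal P(n,K)$ holds for almost all $n$, then $\mathcal P(n,K_n)$ holds for almost all $n$, for some $K_n\to\infty$. Indeed, take the largest $K_n\leq n$ for which it holds.

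A {\em scale} is a sequence $r=(r_n)$ of positive numbers, and $r\ll r'$ means that $r_n/r_n'\to0$. A sequence $\mu=(\mu_n)$ of measures is {\em almost invariant at scale $r$} if
$$\|\gamma\mu_n-\mu_n\|_{r_n}\to0$$
for all $\gamma\in S$, and hence for all $\gamma\in\Gamma$. Theorem \ref{main} will follow by exhaustion from the next statement.

\begin{proposition}\label{piece}
Let $\mu_n$ be probability measures, almost invariant at a scale $r_n=2^{-\ell_n}$, where $\ell_n\to\infty$ are integers. Let $r\ll r'$. Then there are measures $0\leq\mu_n'\leq\mu_n$ and $\tau_n\in\cI$ with
$$\lim|\mu'_n|>0\qquad\mbox{and}\qquad\|\mu'_n-\tau_n\|_{r'_n}\to0.$$
\end{proposition}

\subsection{Almost invariance: local masses}
Let $\mu$ be a sequence of probability measures, almost invariant at a scale $r\to0$. A {\em body} is a compact, convex, symmetric neighborhood of $0$ in $\bR^d$. For a body $E$ and $t>0$, we set
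$$M(x,E)=\mu(x+rE),\qquad M(x,t)=M(x,tB).$$
These numbers are positive on the support of $\mu$.

\begin{lemma}\label{covering}
If the body $E'$ is covered by $N$ translates of $\frac12E$, then every positive measure $\beta$ on $\bT$ satisfies
$$\int\frac{\beta(x+rE')}{M(x,E)}\,d\mu(x)\leq N|\beta|.$$
\end{lemma}

\proof
By Fubini's theorem, the left side is $\int\int_{y+rE'}M(x,E)^{-1}d\mu(x)\,d\beta(y)$. If $x$ lies in a translate of $\frac r2E$, then $x+rE$ contains that translate. So each translate contributes at most $1$ to the inner integral.
\qed

\medskip
Taking $\beta=\mu$, we see that the functions $\log(M(x,E')/M(x,E))$ are uniformly integrable as $n$ varies, and that
\begin{equation}\label{doubling}
\int\frac{M(x,t)}{M(x,1)}\,d\mu\lesssim t^d\qquad(t\geq1).
\end{equation}

\begin{lemma}\label{coupling}
Fix $\gamma\in\Gamma$. There are random pairs $(x,x')$, with both $x$ and $x'$ of law $\mu_n$, such that $|\gamma x-x'|/r\to0$ in probability. For every body $E$ and every $t>1$, the inequalities
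$$M(x,E)\leq t\,M(x',t\gamma E),\qquad M(x',\gamma E)\leq t\,M(x,tE)$$
hold with probability tending to $1$.
\end{lemma}

\proof
Since $W_r(\gamma\mu,\mu)\to0$, there are $\eps_n\to0$ and couplings for which $|\gamma x-x'|\leq\eps_nr$ outside an event of probability at most $\eps_n$. Let $\beta\leq\mu$ be the law of $x$ restricted to this event. For a pair $(x,x')$ outside the event, the coupling carries the part of $\mu-\beta$ lying in $x+rE$ into $x'+r(\gamma E+2\eps_nB)$. This set lies in $x'+rt\gamma E$ for almost all $n$. By Lemma \ref{covering}, we have $\beta(x+rE)\leq(1-1/t)M(x,E)$ with probability tending to $1$. This proves the first inequality. The second follows in the same way, using $\gamma^{-1}$.
\qed

\medskip
We say that $\mu$ is {\em diffuse} at scale $r$ if
\begin{equation}\label{def diffuse}
\lim_{t\to0}\ \lim_n\int\frac{M(x,t)}{M(x,1)}\,d\mu=0.
\end{equation}
We prove Proposition \ref{piece} separately according to whether this condition holds.

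\bigskip
\section{Diffuse measures}\label{diffuse}

In this section we show that a diffuse sequence is close to Haar measure. Almost invariance forces a long, thin ellipsoid to carry as much mass as a ball of the same volume. If there is little mass near its center, then the mass must come from far away, and this forces $\mu$ to have full dimension.

\begin{proposition}\label{haar}
In the setting of Proposition \ref{piece}, suppose that $\mu$ is diffuse at scale $r$. Then $\|\mu-\omega_\infty\|_{r'}\to0$.
\end{proposition}

\subsection{Diffuse measures: full dimension}
For a body $E$, define
$$\Phi(E)=\lim_n\int\log\frac{M(x,E)}{M(x,1)}\,d\mu.$$
This is finite and increasing in $E$, and $\Phi(B)=0$.

\begin{lemma}\label{ellipsoid}
We have $\Phi(2\gamma B)\geq0$ for every $\gamma\in\Gamma$.
\end{lemma}

\proof
Lemma \ref{coupling} and uniform integrability give, for bodies $E,E'$ and $t>1$,
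$$\Phi(t\gamma E)-\Phi(\gamma E')\geq\Phi(E)-\Phi(tE')-2\log t.$$
Replace $E,E'$ by $tE,tE'$ and let $t\downarrow1$. With $\Phi^+(E)=\inf_{t>1}\Phi(tE)$, we find
$$\Phi^+(\gamma E)-\Phi^+(E)\geq\Phi^+(\gamma E')-\Phi^+(E').$$
So this difference does not depend on the body, and it defines a homomorphism $\Gamma\to\bR$. The homomorphism is zero, because $\Gamma$ has finite abelianization. Hence $\Phi(2\gamma B)\geq\Phi^+(\gamma B)=\Phi^+(B)\geq0$.
\qed

\begin{lemma}\label{dimension}
If $\mu$ is diffuse, then $\limsup_{N\to\infty}\Phi(2^NB)/N\geq d\log2$.
\end{lemma}

\proof
Let $s=\lfloor d/2\rfloor$. For a large integer $L$, put $I=(d-s)L$ and $J=sL$. The group $G$ contains a diagonal matrix $a$ with $s$ entries equal to $2^{-I}$ and $d-s$ entries equal to $2^J$. Choose $k$ uniformly at random in $G\cap\SO(d)$. If $v\in kaB$, then $|v|\leq2^J$, and the projection of $k^{-1}v$ to the $s$ short axes has length at most $2^{-I}$. Therefore
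\begin{equation}\label{kernel}
\Prob(v\in kaB)\lesssim\min\{1,(2^I|v|)^{-s}\}\,\mathbf 1_{|v|\leq2^J}.
\end{equation}
Since $sI=(d-s)J$, summing \eqref{kernel} over $v\in\eps^{-1}\bZ^d\setminus\{0\}$ shows that $\eps kaB$ contains a nonzero integer vector with probability $\lesssim\eps^d$. Fix $\eps$ so that this probability is at most $1/2$, and condition on the complementary event. Mahler's criterion then provides $\gamma\in\Gamma$ with $2\gamma B\subset2^{c}kaB$, where $c$ is a fixed positive integer. We obtain a random element $\gamma$ of $\Gamma$, taking finitely many values, such that
$$\Prob(v\in2\gamma B)\lesssim\min\{1,(2^I|v|)^{-s}\}\,\mathbf 1_{|v|\leq2^N},\qquad N=J+c.$$

We split this bound into dyadic shells, noting that $2^{-s(I+j)}=2^{-(d-s)(J-j)}2^{-dj}$. The average of $M(x,2\gamma B)/M(x,1)$ over $\gamma$ is then $\lesssim A_1(x)+A_2(x)$, where
$$A_1=\sum_{i=0}^{I}2^{-i}\,\frac{M(x,2^{i-I})}{M(x,1)},\qquad A_2=\sum_{i=0}^{N}2^{-i}\,b_{N-i},\qquad b_j=\frac{M(x,2^j)}{2^{dj}M(x,1)}.$$
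By Lemma \ref{ellipsoid} and Jensen's inequality, $\lim_n\int\log(A_1+A_2)\,d\mu$ is bounded below independently of $L$. By \eqref{doubling}, we have $\int b_j\,d\mu\lesssim1$, and so $\int(A_1+A_2)\,d\mu\lesssim1$. It follows that the negative part of $\log(A_1+A_2)$ has integral $\lesssim1$ for almost all $n$.

Fix $0<\theta<1/3$. There is thus a $\lambda>0$, independent of $L$, such that $A_1+A_2\geq3\lambda$ outside a set of measure $\theta$, for almost all $n$. By \eqref{def diffuse}, if $L$ is large then $A_1\leq\lambda$ outside a set of measure $\theta$. Also, there is an $i_0=i_0(\theta)$ such that the terms of $A_2$ with $i>i_0$ add up to at most $\lambda$, outside a set of measure $\theta$. At the remaining points, $b_{N-i}\geq\lambda/2$ for some $i\leq i_0$, so that
$$M(x,2^N)\geq\tfrac12\lambda\,2^{d(N-i_0)}M(x,1).$$
Since $M(x,2^N)\geq M(x,1)$ everywhere, we conclude that
$$\Phi(2^NB)\geq(1-3\theta)(dN\log2-C_\theta)$$
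for all large $L$. As $\theta$ is arbitrary, the lemma follows.
\qed

\subsection{Proof of Proposition \ref{haar}}
Let $H_i$ be the Shannon entropy of $\mu$ for the partition of $\bT$ into dyadic cubes of side $2^{-i}$. Let $u_i$ be the probability density that is constant on these cubes and gives them the same masses as $\mu$. Compare the mass of the cube containing $x$ with that of the ball $x+2^{-i}B$. By the covering argument of Lemma \ref{covering}, their ratio and its reciprocal both have $\mu$-integral $\lesssim1$. Jensen's inequality gives
$$H_i=-\int\log\mu(x+2^{-i}B)\,d\mu(x)+O(1).$$
Recalling that $r=2^{-\ell}$, we obtain $H_\ell-H_{\ell-N}\geq\Phi(2^NB)-O(1)$ for almost all $n$.

Fix an integer $K\geq1$ and put $\theta=2^{-K}$. The numbers $d\log2-(H_{i+1}-H_i)$ are non-negative. By Lemma \ref{dimension}, we can choose $N$ so that their average over $\ell-N\leq i<\ell$ is as small as we please. So, for a suitable $N$ and almost all $n$, there is an $i\in[\ell-N,\ell-2K]$ with
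$$2Kd\log2-(H_{i+2K}-H_i)\leq\theta^2.$$
The left side is the relative entropy of $u_{i+2K}$ with respect to $u:=u_i$. Pinsker's inequality gives $\|u_{i+2K}-u\|_{L^1}\lesssim\theta$.

Put $\rho=2^{-i-K}$, so that $r\leq\rho\leq2^Nr$. We have $\|\mu-u_{i+2K}\|_\rho\lesssim\theta$. Hence $\|\mu-u\|_\rho\lesssim\theta$, and $\|\gamma u-u\|_\rho\lesssim\theta$ for $\gamma\in S$ and almost all $n$. Since $u$ is constant on cubes of side $2^{-i}$, translating it by $v$ changes it by $\lesssim2^i|v|$ in $L^1$. The same is true of $\gamma u$ for $\gamma\in S$. For a fixed Schwartz function $\psi$ of integral $1$, convolution with $\psi_\rho$ therefore changes $u$ and $\gamma u$ by $\lesssim\theta$ in $L^1$. From \eqref{smoothing} we get
$$\|\gamma\sqrt u-\sqrt u\|_{L^2}^2\leq\|\gamma u-u\|_{L^1}\lesssim\theta\qquad(\gamma\in S).$$
By property (T) and ergodicity, $\sqrt u$ is within $O(\theta^{1/2})$ of a constant in $L^2$. Thus $\|u-1\|_{L^1}\lesssim\theta^{1/2}$. As $\rho\leq r'$ for almost all $n$, we conclude that $\lim\|\mu-\omega_\infty\|_{r'}\lesssim\theta^{1/2}$. Now let $K\to\infty$.
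\qed

\bigskip
\section{Isolated clusters and the spectral gap}\label{clusters}

We turn to sequences that are not diffuse, beginning with an outline of the argument. A positive part of the measure lies in well-separated clusters. We replace each cluster by an atom and take the square roots of the masses. The Fourier coefficients of the resulting measure are almost invariant in $\ell^2$, at frequencies of size $1/r$. A spectral gap, uniform in $r$, shows that they are close to a function of the greatest common divisor of the frequency. In Section \ref{gcd} we show that such a function can describe separated atoms only if it comes from a sparse set of torsion points.

\subsection{The clusters}

\begin{lemma}\label{atoms}
In the setting of Proposition \ref{piece}, suppose that $\mu$ is not diffuse. After decreasing the scale $r$, there are measures $\mu'\leq\mu$ with $\lim|\mu'|>0$, and positive measures
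$$\sigma=\sum_{p\in X}w(p)\,\delta_p$$
of the same mass as $\mu'$, such that $\|\mu'-\sigma\|_r\to0$ and $\sigma$ is almost invariant at scale $r$. Moreover, distinct points of $X+\bZ^d$ are at distance at least $K_nr_n$, for some $K_n\to\infty$.
\end{lemma}

\proof
Say that a point $x$ in the support of $\mu$ is {\em $K$-isolated} at scale $r$ if
$$M(x,K)\leq(1+1/K)\,M(x,1/K).$$
As \eqref{def diffuse} fails, there is a $\lambda>0$ such that, for each $t\in(0,1)$ and almost all $n$, we have $M(x,t)\geq\lambda M(x,1)$ on a set of measure at least $\lambda$. Given $K\geq2$, apply this with $t=K^{-2J}$. On that set, the $J$ ratios $M(x,K^{2-2i})/M(x,K^{-2i})$, for $1\leq i\leq J$, have product at most $1/\lambda$. If $J$ is large, at least half of them are at most $1+1/K$. So, for some $i\leq J$, a set of measure at least $\lambda/2$ is $K$-isolated at scale $K^{1-2i}r$. By \eqref{monotone} and the diagonal principle, we may decrease $r$ so that $\mu$ remains almost invariant and the set $E(K)$ of $K$-isolated points satisfies
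$$\alpha(K):=\lim_n\mu(E(K))\geq\lambda/2$$
for every $K$.

The sets $E(K)$ decrease with $K$. Let $\alpha=\inf\alpha(K)$. Choose $K_n\to\infty$ with $K_nr_n\leq1/4$ and $\mu(E(K_n))\to\alpha$, and let $\mu'$ be the restriction of $\mu$ to $E(K_n)$.

Fix $\gamma$ and $K$, and take $(x,x')$ as in Lemma \ref{coupling}. Choose $t>1$ with $t^3<1+1/K$. Outside an event of probability tending to $0$, the condition $x\in E(K_n)$ implies
$$M(x',K)\leq t\,M(x,K_n)\leq t^2M(x,1/K_n)\leq t^3M(x',1/K),$$
and so $x'\in E(K)$. The probability that $x\in E(K_n)$ and $x'\notin E(K_n)$ is therefore at most $\alpha(K)-\alpha+o(1)$. As $K$ is arbitrary, it tends to $0$. The same holds with $x$ and $x'$ exchanged, because they have the same law. Hence $\mu'$ is almost invariant.

Finally, suppose that $x,y\in E(K_n)$ and $2r/K_n<|x-y|\leq K_nr/2$. Then $M(y,1/K_n)\leq M(x,1/K_n)/K_n$, and the same holds with $x$ and $y$ exchanged, which is impossible. So $E(K_n)$ splits into clusters of diameter at most $2r/K_n$, at mutual distances at least $K_nr/2$. Move the mass of each cluster to one of its points, and replace $K_n$ by $K_n/2$.
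\qed

\subsection{The square root and its Fourier coefficients}
We keep the notation of Lemma \ref{atoms}, and set
$$\nu=\sum_{p\in X}\sqrt{w(p)}\,\delta_p.$$
Let $\phi$ be a Schwartz function and $g\in G$. For any finitely supported measure $\beta=\sum b(x)\delta_x$ on $\bT$, define
\begin{equation}\label{def F}
F^\beta(x)=r^{-d/2}\int_{\bR^d}\phi\Big(\frac{g^{-1}(x-y)}{r}\Big)\,d\beta(y)=r^{d/2}\sum_{k\in\bZ^d}\hat\beta(k)\,\hat\phi(rkg)\,e(kx).
\end{equation}
Put $\psi=|\phi\circ g^{-1}|^2$ and $\beta^{(2)}=\sum|b(x)|^2\delta_x$. Expanding the square and integrating the off-diagonal terms, we find
\begin{equation}\label{off diagonal}
\big\|\,|F^\beta|^2-\beta^{(2)}*\psi_r\big\|_{L^1}\leq C\sum_{v\in\bR^d\setminus\{0\}}\frac{A_\beta(v)}{(1+|v|/r)^{d+1}},
\end{equation}
where $A_\beta(v)=\sum_{x\in\bT}|b(x)b(x+v)|$. Here $C$ depends only on $\phi$ and on a bound for $\|g\|$. For $\beta=\nu$, the right side tends to $0$, by the separation of $X$ and the inequality $2\sqrt{ww'}\leq w+w'$. Thus
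\begin{equation}\label{square}
\big\|\,|F^\nu|^2-\sigma*\psi_r\big\|_{L^1}\to0,
\end{equation}
uniformly for $g$ in bounded subsets of $G$.

\begin{lemma}\label{fourier}
Fix $R>0$, $\gamma\in\Gamma$, and a bounded set $\Omega\subset G$. Then
\begin{align}
\lim_n\ \sup_{g\in\Omega}\ r^d\sum_{|rkg|\leq R}|\hat\nu(k)|^2&\leq C_R,\label{upper}\\
\lim_n\ r^d\sum_{|rk|\leq R}|\hat\nu(k\gamma)-\hat\nu(k)|^2&=0,\label{invariant}
\end{align}
where $C_R$ does not depend on $\Omega$.
\end{lemma}

\proof
Choose $\phi\geq0$ smooth and compactly supported, with $|\hat\phi|\geq1$ on $RB$. Parseval's identity and \eqref{square} give \eqref{upper} with $C_R=\|\phi\|_{L^2}^2$. Now take $g=1$. For almost all $n$, the bumps in \eqref{def F} have disjoint supports. So $F^\nu=(\sigma*\psi_r)^{1/2}$ and $F^{\gamma\nu}=(\gamma\sigma*\psi_r)^{1/2}$. By \eqref{smoothing},
$$\|F^{\gamma\nu}-F^\nu\|_{L^2}^2\leq\|(\gamma\sigma-\sigma)*\psi_r\|_{L^1}\to0.$$
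This gives \eqref{invariant}, because $\widehat{\gamma\nu}(k)=\hat\nu(k\gamma)$.
\qed

\subsection{The spectral gap}
Let $\cD=\{\xi:1\leq|\xi|\leq3\}$. Normalize Haar measure on $G$ so that $\Gamma$ has covolume $1$. For $t>0$, consider the region
$$\cY(t)=\{\Gamma_1g:\ e_1g\in t\cD\}\subset\Gamma_1\backslash G.$$
Its volume is a fixed multiple of $t^d$.

\begin{lemma}\label{poincare}
There is a compact set $Q\subset G$ with the following property. For every $t>0$ and every bounded measurable function $u$ on $\Gamma_1\backslash G$, with mean $\bar u$ on $\cY(t)$,
$$\int_{\cY(t)}|u-\bar u|^2\lesssim\int_Q\int_{\cY(t)}|u(yh)-u(y)|^2\,dy\,dh.$$
The implied constant does not depend on $t$.
\end{lemma}

\proof
Let $Q_1\subset H$ be a compact Kazhdan set, let $V$ be a compact neighborhood of the identity in $H$, and put $Q_0=V\cup Q_1V$. For a unitary representation $\pi$ of $H$, let $P$ be the average of $\pi$ over $Q_0$. We have
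$$\|\pi(h)v-v\|\leq\|\pi(hh')v-v\|+\|\pi(h')v-v\|$$
for $h\in Q_1$ and $h'\in V$. If $v$ is orthogonal to the invariant vectors, it follows that
$$\|v\|^2\lesssim\frac1{|Q_0|}\int_{Q_0}\|\pi(h)v-v\|^2dh=2\operatorname{Re}\langle v-Pv,v\rangle.$$
So $\|v\|\lesssim\|Pv-v\|$, uniformly in $\pi$.

Choose a bounded Borel map $p:\cD\to G$ with $e_1p(\xi)=\xi$. Normalize Haar measure on $H$ so that $dg=dh\,d\xi$ in the coordinates $g=hp(\xi)$. Choose $a\in G$ with $e_1a=te_1$; it normalizes $H$. The space $Z=(a^{-1}\Gamma_1a)\backslash H$ has finite volume, and the map $(z,\xi)\mapsto\Gamma_1azp(\xi)$ identifies $Z\times\cD$ with $\cY(t)$ as measure spaces. Put $u_\xi(z)=u(\Gamma_1azp(\xi))$, and let $\pi$ be the representation of $H$ on $L^2(Z)$. Its invariant vectors are the constants.

Let $Q$ be a compact set containing all the elements $h'=p(\xi)^{-1}hp(\xi')$ with $h\in Q_0$ and $\xi,\xi'\in\cD$. Right multiplication by $h'$ sends $(z,\xi)$ to $(zh,\xi')$. For fixed $\xi$, we have $dh'=dh\,d\xi'$. If $\mathcal E$ denotes the double integral in the statement, then
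$$\int_\cD\int_\cD\int_{Q_0}\|\pi(h)u_{\xi'}-u_\xi\|^2\,dh\,d\xi'\,d\xi\leq\mathcal E.$$
Let $v$ be the average of $u_\xi$ over $\cD$; its mean on $Z$ is $\bar u$. By convexity, we have $\int_\cD\|Pv-u_\xi\|^2d\xi\lesssim\mathcal E$ and $\|Pv-v\|^2\lesssim\mathcal E$. Hence $\|Pv-\bar u\|^2\leq\|v-\bar u\|^2\lesssim\mathcal E$, and the lemma follows from the triangle inequality.
\qed

\medskip
For a sequence $a=(a(q))_{q\geq1}$, we use the norm
$$\|a\|^2=\sum_{q\geq1}|a(q)|^2(qr)^{-d}.$$
We write $\gcd k$ for the greatest common divisor of the coordinates of $k\neq0$.

\begin{proposition}\label{gcd approx}
There are a bounded sequence $g=g_n$ in $G$ and real sequences $a=a_n$, with $\|a\|\lesssim1$, such that
$$\sum_{rkg\in\cD}\big|r^{d/2}\hat\nu(k)-a(\gcd k)\big|^2\to0.$$
\end{proposition}

\proof
Let $\cF\subset G$ be a Borel fundamental domain for the left action of $\Gamma$. Fix a bounded set $\Omega_0\subset\cF$ of volume at least $1/2$. Given $\theta>0$, choose a bounded set $\Omega$ with $\Omega_0\subset\Omega\subset\cF$ and volume at least $1-\theta$. For each $q\geq1$, define a function on $\Gamma_1\backslash G$ by
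$$u_q(\Gamma_1\gamma g)=r^{d/2}\,\mathbf 1_\Omega(g)\,\hat\nu(qe_1\gamma)\qquad(\gamma\in\Gamma,\ g\in\cF).$$
Setting $k=qe_1\gamma$ identifies $\cY(1/(qr))$ with the set of pairs $(k,g)$ for which $\gcd k=q$, $g\in\cF$ and $rkg\in\cD$. Let $a(q)$ be the mean of $u_q$ on this region. It is real, by the symmetry $k\mapsto-k$. Jensen's inequality and \eqref{upper} give $\|a\|\lesssim1$ for almost all $n$, with a constant independent of $\theta$.

For $h\in Q$ and $g\in\cF$, write $gh=\gamma g'$ with $\gamma\in\Gamma$ and $g'\in\cF$. The map $g\mapsto g'$ preserves volume. Summing Lemma \ref{poincare} over $q$, we get
\begin{multline*}
\int_\cF\sum_{rkg\in\cD}\big|r^{d/2}\mathbf 1_\Omega(g)\hat\nu(k)-a(\gcd k)\big|^2dg\\
\lesssim\int_Q\int_\cF r^d\sum_{rkg\in\cD}\big|\mathbf 1_\Omega(g')\hat\nu(k\gamma)-\mathbf 1_\Omega(g)\hat\nu(k)\big|^2dg\,dh.
\end{multline*}
When $g$ and $g'$ both lie in $\Omega$, the element $\gamma$ lies in the finite set $\Gamma\cap\Omega Q\Omega^{-1}$. This part of the integral tends to $0$ by \eqref{invariant}. For each $h$, the set where exactly one of $g,g'$ lies in $\Omega$ has volume at most $2\theta$. There the integrand is $\lesssim1$ by \eqref{upper}, since $|rk\gamma g'|=|rkgh|\lesssim1$. So the right side is $\lesssim\theta$ for almost all $n$. Hence the sum in the proposition is $\lesssim\theta$ for some $g\in\Omega_0$. We conclude by the diagonal principle.
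\qed

\bigskip
\section{Functions of the greatest common divisor}\label{gcd}

We keep the bounded sequence $g$ of Proposition \ref{gcd approx}. We fix a Schwartz function $\phi$ with $\|\phi\|_{L^2}=1$, whose Fourier transform is supported in the ball of radius $1$ about $2e_1$. This ball lies in $\cD$. To any complex sequence $a$ we attach the trigonometric polynomial
$$f^a(x)=\sum_{k\neq0}a(\gcd k)\,\hat\phi(rkg)\,e(kx)=\sum_mf_m^a(mx),$$
where
$$f_m^a(t)=\sum_{q\geq1}a(q)\,\hat\phi(rqmg)\,e(qt).$$
Here $m$ runs over the primitive vectors for which the first coordinate of $mg$ is positive. Any two of them are linearly independent, so the functions $x\mapsto mx\in\bR/\bZ$ are uniformly distributed and pairwise independent on $(\bT,\omega_\infty)$. For a given $q$, only vectors with $|m|\asymp1/(qr)$ contribute, and there are $\lesssim(qr)^{-d}$ of them. Therefore
\begin{equation}\label{L2}
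\|f^a\|_{L^2}^2=\sum_m\|f_m^a\|_{L^2}^2\lesssim\|a\|^2.
\end{equation}

\subsection{The fourth moment}
The function $f^a$ can concentrate near the torsion points of one order $q$, or near a family of hyperplanes $mx=\mathrm{const}$. The next result shows that these are the only sources of concentration.

\begin{proposition}\label{fourth}
Suppose that $\|a\|\leq\lambda$, that $|a(q)|\leq\lambda(qr)^d$ for all $q$, and that $\|f_m^a\|_{L^\infty}\leq\lambda$ for all $m$. Then $\|f^a\|_{L^4}\lesssim\lambda$.
\end{proposition}

We will use a standard consequence of Minkowski's second theorem. If a ball of radius $R$ about the origin contains $l$ independent vectors of a lattice of rank $l$ and covolume $V$, then it contains $\lesssim R^l/V$ points of the lattice.

\begin{lemma}\label{coplanar}
Let $1\leq K_1\leq K_2\leq K_3\leq K_4$. The number of quadruples of pairwise independent primitive vectors $m_i\in\bZ^d$ that lie in a common plane and satisfy $K_i\leq|m_i|<2K_i$ is
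$$\lesssim(K_1K_2)^{d-2}(K_3K_4)^2.$$
\end{lemma}

\proof
Let $\Pi$ be the plane, and suppose that $\Pi\cap\bZ^d$ has covolume in $[V,2V)$, where $V$ is a power of $2$. Then $1\leq V\lesssim K_1K_2$. Given $\Pi$, there are $\lesssim(K_2K_3K_4)^2/V^3$ choices for $(m_2,m_3,m_4)$.

We claim that there are $\lesssim K_1^2V^{d-1}$ pairs $(m_1,\Pi)$. By a theorem of Schmidt \cite{Schmidt}, there are $\lesssim V^d$ rational planes of covolume less than $2V$. Each contains $\lesssim K_1+K_1^2/V$ integer vectors of length less than $2K_1$. This proves the claim for $V\leq K_1$. For $V>K_1$, fix $m_1$ and project $\bZ^d$ orthogonally to $m_1^\perp$. The image is a lattice of covolume $1/|m_1|$, generated by vectors of length at most $1$. The plane $\Pi$ is determined by a vector of this lattice of length at most $2V/K_1$, and there are $\lesssim K_1(V/K_1)^{d-1}$ of those. As there are $\lesssim K_1^d$ choices for $m_1$, the claim follows.

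The total is therefore $\lesssim(K_1K_2K_3K_4)^2\sum_VV^{d-4}$. Since $d\geq5$, the sum is $\lesssim(K_1K_2)^{d-4}$.
\qed

\proof[Proof of Proposition \ref{fourth}]
We may take $\lambda=1$. Write $f=f^a$, $v_m(x)=f^a_m(mx)$, and $R=(\sum|v_m|^2)^{1/2}$. Pairwise independence gives
$$\int R^4\leq\Big(\sum_m\|v_m\|_{L^2}^2\Big)^2+\sum_m\|v_m\|_{L^4}^4\lesssim1.$$
Let $D$ be the sum of $v_{m_1}v_{m_2}\overline{v_{m_3}v_{m_4}}$ over quadruples of distinct vectors. By inclusion and exclusion, $|f|^4-D$ is a fixed linear combination of products of power sums. Each product contains a factor of degree at least $2$, and a factor of degree $j\geq2$ is bounded by $R^j$. So
$$\big||f|^4-D\big|\lesssim R^2|f|^2+R^3|f|+R^4,$$
and Young's inequality gives $\int|f|^4\lesssim1+|\int D|$.

Now $|\int D|$ is at most a constant times the sum of $\prod|a(q_i)|$ over the solutions of
\begin{equation}\label{relation}
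q_1m_1+q_2m_2=q_3m_3+q_4m_4
\end{equation}
with pairwise independent primitive $m_i$ and with $rq_i|m_i|\asymp1$. The vectors $m_i$ span a space of dimension $3$ or $2$.

{\em Dimension three.} Fix $q_1,\ldots,q_4$, with greatest common divisor $h$. Each of the $d$ coordinates of $(q_1m_1,\ldots,q_4m_4)$ gives a vector of length $\lesssim1/r$ in the lattice
$$\{l\in\bZ^4:\ q_i\mid l_i,\ l_1+l_2=l_3+l_4\}.$$
This lattice has rank $3$ and covolume $2q_1q_2q_3q_4/h$. If there is a solution of dimension three, then three of these vectors are independent. So the number of such solutions is $\lesssim(r^{-3}h/(q_1q_2q_3q_4))^d$. Put $z(q)=|a(q)|(qr)^{-d}\leq1$. By Minkowski's inequality, the total contribution is
$$\lesssim\sum_{h\geq1}(hr)^d\Big(\sum_{l\geq1}z(lh)\Big)^4\leq\Big(\sum_{l\geq1}l^{-d/4}\Big)^4\sum_{q\geq1}z(q)^4(qr)^d.$$
The first factor is finite because $d\geq5$, and the second is at most $\|a\|^2\leq1$.

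{\em Dimension two.} Fix the vectors $m_i$. In \eqref{relation}, each of the pairs $(q_1,q_2)$ and $(q_3,q_4)$ determines the other. By the Cauchy--Schwarz inequality, the sum over the $q_i$ is at most
$$\prod_{i=1}^4\Big(\sum_{rq|m_i|\asymp1}|a(q)|^2\Big)^{1/2}.$$
If $2^j\leq|m_i|<2^{j+1}$, then the $i$-th factor is $\lesssim2^{-jd/2}y_j$, where
$$y_j^2=\sum_{2^jrq\asymp1}|a(q)|^2(qr)^{-d},\qquad\sum_jy_j^2\lesssim1.$$
Order the four vectors by length and apply Lemma \ref{coplanar}. The total contribution is
\begin{multline*}
\lesssim\sum_{j_1\leq j_2\leq j_3\leq j_4}y_{j_1}y_{j_2}y_{j_3}y_{j_4}\,2^{-(d/2-2)(j_3+j_4-j_1-j_2)}\\
\lesssim\sum_{l\geq0}(l+1)^2\,2^{-l/2}\sum_jy_jy_{j+l}\lesssim1.
\end{multline*}
This completes the proof.
\qed

\subsection{Orthogonality to the clusters}
Let $F=F^\nu$, formed with the present $\phi$ and $g$. Let $U$ be the union of the balls of radius $K_n^{1/2}r$ about the points of $X$. By \eqref{square}, the function $F$ is bounded in $L^2$, and $\int_{\bT\setminus U}|F|^2\to0$. Also
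$$\|F\|_{L^1}\lesssim r^{d/2}\sum_p\sqrt{w(p)}\leq(r^d\,\#X)^{1/2}\to0.$$
By interpolation, $\|F\|_{L^{4/3}}\to0$.

\begin{proposition}\label{orthogonal}
Fix $\lambda\geq1$. If $a=a_n$ satisfies $\|a\|\lesssim1$ and $|a(q)|\leq\lambda(qr)^d$ for all $q$, then $\langle F,f^a\rangle\to0$.
\end{proposition}

\proof
Fix $\Lambda\geq\lambda$. For $j\geq0$, put
$$h_j(t)=\sum_{2^j\leq q<2^{j+1}}a(q)e(qt),\qquad h_j''=h_j\mathbf 1_{|h_j|>\Lambda},\qquad h_j'=h_j-h_j''.$$
Then $\sum_j(2^jr)^{-d}\|h_j\|_{L^2}^2\lesssim1$. Since $\|h_j''\|_{L^1}\leq\|h_j\|_{L^2}^2/\Lambda$, we get
\begin{equation}\label{spikes}
\sum_j(2^jr)^{-d}\|h_j''\|_{L^1}\lesssim1/\Lambda.
\end{equation}
Choose a smooth function $\chi$, supported in $(1/2,4)$ and equal to $1$ on $[1,2]$. We have $a=a'+a''$, where
$$a'(q)=\sum_j\chi(2^{-j}q)\,\widehat{h_j'}(q),\qquad a''(q)=\sum_j\chi(2^{-j}q)\,\widehat{h_j''}(q).$$
Both sequences have norm $\lesssim1$. By \eqref{spikes}, we have $|a''(q)|\lesssim(qr)^d/\Lambda$, and so $|a'(q)|\lesssim\Lambda(qr)^d$.

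Let $\kappa_{j,m}$ be the function on $\bR/\bZ$ with Fourier coefficients $\chi(2^{-j}q)\hat\phi(rqmg)$. It vanishes unless $2^jr|m|\asymp1$. In that case the function $t\mapsto\chi(t)\hat\phi(t2^jrmg)$ has uniformly bounded derivatives, so $\|\kappa_{j,m}\|_{L^1}\lesssim1$ by Poisson summation. We have $f_m^{a'}=\sum_jh_j'*\kappa_{j,m}$, and likewise for $a''$. Consequently
$$\|f_m^{a'}\|_{L^\infty}\lesssim\Lambda\qquad\mbox{and}\qquad\sum_m\|f_m^{a''}\|_{L^1}\lesssim1/\Lambda.$$
Proposition \ref{fourth} gives $\|f^{a'}\|_{L^4}\lesssim\Lambda$, and hence $\langle F,f^{a'}\rangle\to0$.

It remains to treat $f^{a''}=\sum v_m$, where $v_m(x)=f_m^{a''}(mx)$. Let
$$E_m=\{|v_m|>1\},\qquad u_m=v_m\mathbf 1_{E_m},\qquad u=\sum_mu_m.$$
The sets $E_m$ have total measure $\lesssim1/\Lambda$. Pairwise independence gives the three estimates
\begin{align*}
\|f^{a''}-u\|_{L^2}^2&\leq\sum_m\|v_m\|_{L^1}+\Big(\sum_m\|v_m\|_{L^1}\Big)^2\lesssim1/\Lambda,\\
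\|u\|_{L^2}^2&\leq\sum_m\|u_m\|_{L^2}^2+O(1/\Lambda),\\
\sum_{m\neq m'}\int_{E_{m'}}|u_m|^2&\lesssim1/\Lambda.
\end{align*}
Let $E$ be the set of points that lie in at most one $E_m$. On $E$ we have $|u|^2=\sum|u_m|^2$. The third estimate shows that $\int_E|u|^2\geq\sum\|u_m\|_{L^2}^2-O(1/\Lambda)$, and the second then gives $\int_{\bT\setminus E}|u|^2\lesssim1/\Lambda$. Hence
$$\int_U|u|^2\leq\sum_m\int_U|u_m|^2+O(1/\Lambda).$$
Each $u_m$ is invariant under translation along any line in the kernel of $m$. By the separation of $X$, a segment of length $K_nr/2$ meets $U$ in a proportion $\lesssim K_n^{-1/2}$ of its length. Averaging over such translations gives $\int_U|u_m|^2\lesssim K_n^{-1/2}\|u_m\|_{L^2}^2$. Since $F$ is concentrated on $U$, we conclude that $\lim|\langle F,f^{a''}\rangle|\lesssim\Lambda^{-1/2}$. Now let $\Lambda\to\infty$.
\qed

\bigskip
\section{Proofs of Theorem \ref{main} and its corollaries}

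\subsection{Proof of Proposition \ref{piece}}
If $\mu$ is diffuse, we take $\mu'=\mu$ and $\tau=\omega_\infty$, by Proposition \ref{haar}. Otherwise we take $\mu'$ and $\sigma$ from Lemma \ref{atoms}, and $a$ from Proposition \ref{gcd approx}. Then $\|F-f^a\|_{L^2}\to0$.

For fixed $\lambda\geq1$, let $a^\lambda$ be the restriction of $a$ to the set of $q$ with $|a(q)|\leq\lambda(qr)^d$. The functions $f^{a^\lambda}$ and $f^{a-a^\lambda}$ have disjoint sets of frequencies. So Proposition \ref{orthogonal} gives
$$\|f^{a^\lambda}\|_{L^2}^2=\langle f^a,f^{a^\lambda}\rangle=\langle F,f^{a^\lambda}\rangle+o(1)\to0.$$
By the diagonal principle, this remains true for some $\lambda=\lambda_n\to\infty$. We replace $a$ by $a-a^\lambda$. We still have $\|F-f^a\|_{L^2}\to0$, and now
$$\sum_{a(q)\neq0}(qr)^d\leq\|a\|^2/\lambda^2\to0.$$
Choose $L=L_n\to\infty$ so slowly that this sum, multiplied by $L^{d+1}$, still tends to $0$.

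Let $\mob$ denote the M\"obius function, and let $\upsilon_j$ be the uniform probability measure on the $j$-torsion subgroup of $\bT$. Thus $\hat\upsilon_j(k)=\mathbf 1_{j\mid k}$. Define the signed measure
$$\beta=r^{-d/2}\sum_qa(q)\sum_{l\leq L}\mob(l)\,\upsilon_{lq}=\sum_xb(x)\,\delta_x.$$
The real number $b(x)$ depends only on the order of $x$, and the support $Z$ of $\beta$ satisfies $r^d\,\#Z\to0$. We set
$$\tau=\beta^{(2)}=\sum_xb(x)^2\,\delta_x\in\cI.$$

If the sum over $l$ were not truncated, then $r^{d/2}\hat\beta(k)$ would equal $a(\gcd k)$ for $k\neq0$. When $\gcd k=q$, the truncation changes this value by at most $\sum_{j\mid q,\,j>L}\sigma_0(j)|a(q/j)|$, where $\sigma_0(j)$ is the number of divisors of $j$. The sequence $q\mapsto\mathbf 1_{j\mid q}\,a(q/j)$ has norm $j^{-d/2}\|a\|$. By \eqref{L2},
$$\|F^\beta-f^a\|_{L^2}\lesssim\sum_{j>L}\sigma_0(j)\,j^{-d/2}\to0.$$
Hence $\|F-F^\beta\|_{L^2}\to0$.

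We now apply \eqref{off diagonal} to $\beta$. The function $A_\beta$ on $\bT$ is supported on torsion points. It is $\SL_d(\bZ)$-invariant, so it depends only on the order. There are $\gtrsim q^d$ points of order $q$ in $\bT$, while
$$\sum_{v\in q^{-1}\bZ^d\setminus\{0\}}(1+|v|/r)^{-d-1}\lesssim(qr)^d.$$
Therefore
$$\big\|\,|F^\beta|^2-\tau*\psi_r\big\|_{L^1}\lesssim r^d\sum_{v\in\bT}A_\beta(v)=r^d\Big(\sum_x|b(x)|\Big)^2\leq r^d\,\#Z\,|\tau|.$$
Since $\int\psi=1$ and $F^\beta$ is bounded in $L^2$, this shows that $|\tau|$ is bounded, and then that the left side tends to $0$. Together with \eqref{square}, we obtain $\|(\sigma-\tau)*\psi_r\|_{L^1}\to0$. As $r\ll r'$, it follows from \eqref{smoothing} that $\|\sigma-\tau\|_{r'}\to0$. Thus $\|\mu'-\tau\|_{r'}\to0$.
\qed

\subsection{Proof of Theorem \ref{main}}
Suppose that the theorem fails for some $\eta$. Then there are probability measures $\mu_n$, almost invariant at a scale $r$, such that $W_{r_n}(\mu_n,\nu)>\eta$ for every probability measure $\nu\in\cI$. This inequality forces $r_n\leq\sqrt d/\eta$.

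Call a sequence $0\leq\mu'\leq\mu$ {\em good} if $\|\mu'-\tau\|_r\to0$ for some sequence $\tau$ in $\cI$. By the diagonal principle, there is a good sequence $\mu'$ for which $\lim|\mu'|$ is maximal. Good sequences are almost invariant at scale $r$, and so is $\mu-\mu'$.

Suppose that $\lim|\mu-\mu'|>0$. By \eqref{monotone}, the sequence $\mu-\mu'$ is also almost invariant at some scale $\rho\ll r$, which we may take to consist of powers of $2$. Since $r$ is bounded, $\rho\to0$. Apply Proposition \ref{piece} to the normalization of $\mu-\mu'$, with the scales $\rho\ll r$. We obtain a good sequence $\mu''\leq\mu-\mu'$ with $\lim|\mu''|>0$. Then $\mu'+\mu''$ is good, which contradicts maximality.

Hence $|\mu-\mu'|\to0$, and $\|\mu-\tau\|_r\to0$ for some sequence $\tau$ in $\cI$. In particular $|\tau|\to1$, and $W_r(\mu,\tau/|\tau|)\to0$. This is a contradiction.
\qed

\subsection{Proofs of Corollaries \ref{linear} and \ref{closing}}

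\proof[Proof of Corollary \ref{linear}]
Take $\eps$ from Theorem \ref{main} and put $r=\delta/\eps$. Since $W_r\leq W/r$, the theorem provides $\nu$ with $W_r(\mu,\nu)\leq\eta$. An optimal coupling for $W_r$ gives mass at most $\eta$ to the set $\{|x-y|>r\}$. So we may take $C=1/\eps$.
\qed

\proof[Proof of Corollary \ref{closing}]
Apply Corollary \ref{linear} to $\mu=\frac1N\sum\delta_{x_i}$, with $\eta/2$ in place of $\eta$. We obtain a constant $C_1$, a measure $\nu$ as in \eqref{algebraic}, and a coupling. A ball of radius $\rho$ has $\omega_q$-measure $\lesssim(\rho+1/q)^d$, for every $q\leq\infty$. So the terms of $\nu$ with $q>C_2N^{1/d}$, including the Haar term, give the union of the balls $x_i+C_1\delta B$ a mass $\lesssim(C_1c+1/C_2)^d$. This is at most $\eta/2$ if $c$ is small and $C_2$ is large. Outside a mass $\eta$, the coupling therefore pairs $x_i$ with a point within $C_1\delta$ of it whose order is at most $C_2N^{1/d}$.
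\qed

\bigskip
\section{Proof of Theorem \ref{heights}}

\subsection{The canonical height as an energy}
Over any disk in $Y$, a basis of periods identifies $\mathcal A$ with the product of the disk and $\bT$. The sections that are constant in these coordinates are holomorphic. The line bundle defining $\hat h$ has a {\em Betti form} $\Theta$. This is a smooth semipositive $(1,1)$-form on $\mathcal A(\bC)$ that is positive on the fibers, and whose kernel is tangent to the constant sections \cite[\S2]{CGHX}.

Let $P$ have degree $D$ over $\bC(Y)$, and let $C_P\subset\mathcal A$ be the corresponding curve. The form $\Theta$ is the Green current of multiplication by $2$. By \cite[Theorem B]{GV}, the canonical height is the mass of this current on $C_P$:
$$\hat h(P)=\frac1D\int_{C_P}\Theta.$$

Let $V\subset Y$ be a relatively compact coordinate disk. Away from finitely many branch points, let $x_1(t),\ldots,x_D(t)\in\bT$ be the local branches of $C_P$, so that $\mu_{P,t}=\frac1D\sum\delta_{x_i(t)}$. The projection of a tangent vector to the fiber, along the kernel of $\Theta$, is complex linear. So $\Theta$ restricts on the $i$-th branch to at least $c_V\|dx_i\|^2$ times the area form, where $c_V>0$ does not depend on $P$. By the Cauchy--Schwarz inequality, the function $\mathcal E(t)=\frac1D\sum\|dx_i(t)\|$ satisfies
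\begin{equation}\label{energy}
\int_V\mathcal E\leq C_V\,\hat h(P)^{1/2}.
\end{equation}

\subsection{Transport along loops}
For almost every pair $t,t'\in V$, the segment $[t,t']$ avoids the branch points. Following the branches along it shows that $W(\mu_{P,t},\mu_{P,t'})\leq\int_{[t,t']}\mathcal E$. We average over $t$ and $t'$, as in the proof of the Poincar\'e inequality on a disk, and use \eqref{energy} to get
$$\int_V\int_VW(\mu_{P,t},\mu_{P,t'})\leq C_V'\,\hat h(P)^{1/2}.$$

For each $\gamma\in S$, fix a chain of overlapping disks that starts and ends at $U$, along which the coordinates change by $\gamma$. Choosing a random point in each overlap and using the triangle inequality, we find
$$\int_U\int_UW(\gamma\mu_{P,t},\mu_{P,t'})\lesssim\hat h(P)^{1/2}\qquad(\gamma\in S\cup\{1\}),$$
with a constant independent of $P$. So there is a $t_0\in U$ such that the integral over $t'$ alone, with $t=t_0$, is $\lesssim\hat h(P)^{1/2}$ for all these $\gamma$. In particular,
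$$W(\gamma\mu_{P,t_0},\mu_{P,t_0})\lesssim\hat h(P)^{1/2}\qquad(\gamma\in S).$$
Corollary \ref{linear}, with $\eta/2$ in place of $\eta$, gives $\nu\in\cI$ and a coupling of $\mu_{P,t_0}$ with $\nu$.

By Markov's inequality, $W(\mu_{P,t},\mu_{P,t_0})\lesssim\eta^{-1}\hat h(P)^{1/2}$ for all $t\in U$ outside a set of area at most $\eta$. For such $t$, an optimal coupling of $\mu_{P,t}$ and $\mu_{P,t_0}$ moves all but a mass $\eta/2$ by $\lesssim\eta^{-2}\hat h(P)^{1/2}$. Composing the two couplings proves the theorem.
\qed

\bigskip
\section{Almost invariance, illustrated}\label{examples}

We close with examples that explain the form of the statements in the introduction.

\subsection{The distance and the exceptional mass}
Let $\mu=\delta_x$, where $|x|=t$ is small and positive. The generators move $\mu$ by $\lesssim t$. Every $\omega_q$, for $q\leq\infty$, gives mass $\lesssim t^d$ to the punctured ball $2tB\setminus\{0\}$. So any coupling of $\mu$ with a measure in $\cI$ moves most of the mass by at least $t/2$. The distance $C\delta$ in Corollary \ref{linear} therefore cannot be replaced by $o(\delta)$.

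Next, fix a non-torsion point $x$, and let $\mu=(1-t)\delta_0+t\delta_x$. Again the generators move $\mu$ by $\lesssim t$. Suppose that all of its mass could be moved by at most $Ct$ to give a measure $\nu\in\cI$. Then $\nu$ would be supported in two balls of radius $Ct$. It would also charge the ball about $x$, which contains no torsion points of bounded order as $t\to0$. This is impossible, because the support of $\omega_q$ becomes dense as $q\to\infty$. So one cannot take $\eta=0$ in Corollary \ref{linear}.

\subsection{Finite sets}
Let $N=q^d$, and choose one point arbitrarily in each cube of the grid of side $1/q$. Since $\Gamma$ permutes the vertices of the grid, these points satisfy the displayed inequality of Corollary \ref{closing} with $\delta\lesssim N^{-1/d}$. At that size of error, almost invariance says nothing about the position of the points inside their cubes. Corollary \ref{closing} shows that arithmetic structure appears as soon as the error is smaller by a constant factor.

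Finally, the set of all points of order at most $Q$ is exactly invariant. It has about $Q^{d+1}$ elements, and each orbit carries a proportion $O(1/Q)$ of them. So the approximating points in Corollary \ref{closing} cannot be confined to a bounded number of orbits.

\bigskip
\begin{thebibliography}{BFLM}

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe, and A. Valette. {\em Kazhdan's Property (T)}. Cambridge University Press, 2008.

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint. Mesures stationnaires et ferm\'es invariants des espaces homog\`enes. {\em Ann. of Math.} {\bf 174} (2011), 1111--1162.

\bibitem[BFLM]{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, and S. Mozes. Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus. {\em J. Amer. Math. Soc.} {\bf 24} (2011), 231--280.

\bibitem[BIS]{BISG} R. Boutonnet, A. Ioana, and A. Salehi Golsefidy. Local spectral gap in simple Lie groups and applications. {\em Invent. Math.} {\bf 208} (2017), 715--802.

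\bibitem[Bu]{Burger} M. Burger. Kazhdan constants for $\SL(3,\bZ)$. {\em J. Reine Angew. Math.} {\bf 413} (1991), 36--67.

\bibitem[CGHX]{CGHX} S. Cantat, Z. Gao, P. Habegger, and J. Xie. The geometric Bogomolov conjecture. {\em Duke Math. J.} {\bf 170} (2021), 247--277.

\bibitem[EMV]{EMV} M. Einsiedler, G. Margulis, and A. Venkatesh. Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces. {\em Invent. Math.} {\bf 177} (2009), 137--212.

\bibitem[EMM]{EMM} A. Eskin, G. Margulis, and S. Mozes. Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. {\em Ann. of Math.} {\bf 147} (1998), 93--141.

\bibitem[FGR]{FGR} D. Finamore, A. M. de S\'a Gomes, and C. S. Rodrigues. Pushforward dynamics on Wasserstein spaces and measure rigidity. Preprint, arXiv:2609.00451.

\bibitem[GV]{GV} T. Gauthier and G. Vigny. The geometric dynamical Northcott and Bogomolov properties. arXiv:1912.07907.

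\bibitem[GMSY]{GMSY} I. Gekhtman, S. Machado, O. Solan, and Y. Yifrach. The structure of almost stationary measures. Preprint, arXiv:2608.01466.

\bibitem[GMP]{GMP} \L. Grabowski, A. M\'ath\'e, and O. Pikhurko. Measurable equidecompositions for group actions with an expansion property. {\em J. Eur. Math. Soc.} {\bf 24} (2022), 4277--4326.

\bibitem[GS]{GS} Y. Guivarc'h and A. N. Starkov. Orbits of linear group actions, random walks on homogeneous spaces and toral automorphisms. {\em Ergodic Theory Dynam. Systems} {\bf 24} (2004), 767--802.

\bibitem[HdS]{HdS} W. He and N. de Saxc\'e. Linear random walks on the torus. {\em Duke Math. J.} {\bf 171} (2022), 1061--1133.

\bibitem[HS]{HS} M. Hochman and P. Shmerkin. Local entropy averages and projections of fractal measures. {\em Ann. of Math.} {\bf 175} (2012), 1001--1059.

\bibitem[Kl]{Kloeckner} B. Kloeckner. Optimal transport and dynamics of expanding circle maps acting on measures. {\em Ergodic Theory Dynam. Systems} {\bf 33} (2013), 529--548.

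\bibitem[Mu]{Muchnik} R. Muchnik. Semigroup actions on $\bT^n$. {\em Geom. Dedicata} {\bf 110} (2005), 1--47.

\bibitem[PV]{PV} S. Popa and S. Vaes. Cocycle and orbit superrigidity for lattices in $\SL(n,\bR)$ acting on homogeneous spaces. In {\em Geometry, Rigidity, and Group Actions}, University of Chicago Press, 2011, 419--451.

\bibitem[Ro]{Rogers} C. A. Rogers. Mean values over the space of lattices. {\em Acta Math.} {\bf 94} (1955), 249--287.

\bibitem[Sc]{Schmidt} W. M. Schmidt. Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height. {\em Duke Math. J.} {\bf 35} (1968), 327--339.

\end{thebibliography}

\end{document}
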